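\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,sectsty}
\sectionfont{\centering\normalfont\scshape}
\subsectionfont{\centering\normalfont}
\newtheorem{theorem}{\sc Theorem}
\newtheorem{prop}{\sc Proposition}
\newtheorem{lemma}{\sc Lemma}
\newtheorem{defn}{\sc Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RB}{\textsc{Rev}_B}
\newcommand{\RD}{\textsc{Rev}_D}

\begin{document}

\title{\Large\textbf{Selling many goods to budget-constrained buyers\\ and their managers in dominant strategies}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A seller offers many goods to independent buyers. Each buyer has additive values and a private budget, all of which may be arbitrarily correlated. We show that some dominant-strategy mechanism earns at least $1/60$ of the optimal Bayesian revenue, and at least $1/4$ of it if there are no budgets. A constant bound also holds under unit demand. Earlier constant bounds for many goods required independence across goods. We then replace each buyer by the manager-agent pair of Mishra and Paramahamsa (2022). A constant bound survives under their two assumptions: the budget is public, and the agent's values are at least the manager's. If either assumption is dropped, dominant strategies can lose a factor of order $\log k/\log\log k$ with $k$ goods. This order is exact when budgets are public.
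\end{abstract}

\section{Introduction}

Several buyers compete for several goods. Each knows her value for every good and the most she is able to pay. The seller knows only how this information is distributed, and that it is independent across buyers. He can use a Bayesian mechanism, in which truthful reporting is optimal for a buyer who holds correct beliefs about her rivals. Or he can use a dominant-strategy mechanism, in which it is optimal whatever the rivals report.

How much revenue does the second choice cost? With one good and no budgets it costs nothing (Myerson, 1981). The optimal auction in that model is deterministic, it offers each buyer a single price, and it works in dominant strategies. The first two properties fail badly when types are multidimensional. With correlated values, insisting on either can lose all but an arbitrarily small fraction of the revenue (Briest et al., 2015; Hart and Nisan, 2019). Yao (2015) asked about the third. He showed that it costs at most a factor $9$ if there are no budgets and all values of all buyers are mutually independent.

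Our main result is that dominant strategies cost only a constant factor, with no assumption on how a buyer's values and budget are related. The constant does not depend on the number of buyers, the number of goods, or the distributions. We do not need to describe the optimal mechanism. We take an arbitrary Bayesian mechanism and convert it.

Our starting point is Mishra and Paramahamsa (2022), in which the buyer is a firm. The firm's agent can spend up to a budget on her own authority, and she can hand the decision to a manager who has different values and no spending limit. They find the optimal mechanism for one firm and one good. They assume that the budget is public and that the agent's value is at least the manager's, and they list the removal of these two assumptions as open directions. We show that with many firms and goods, each assumption is essential for our question. When both hold, dominant strategies cost a constant factor. When either fails, the cost is unbounded. So private budgets alone do limited harm, and so does delegation under their assumptions, but private budgets together with delegation do not.

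\subsection{An illustration}

Suppose that a Bayesian mechanism, averaged over the rivals' reports, offers a buyer good $1$ for a price of $10$ or good $2$ for a price of $2$. A buyer with values $(100,92)$ is just willing to pay $10$. If she learns that her rivals' reports make good $1$ slightly harder to get, she switches and pays $2$.

A familiar remedy is to halve both prices. She then stays with good $1$ as long as competition costs her less than $4$. But this margin is proportional to prices, while the harm from rationing is proportional to values. Withholding good $1$ with probability $0.05$ already makes her switch.

It is better to charge for congestion than to ration. Treat each outcome of the Bayesian mechanism as a {\sl ticket}, sold at a discount. A ticket lets its holder buy the listed goods, each at the highest value that a rival reports for it. Competition now costs her the smaller of her value and a rival's value. In total, this is comparable to the revenue from posting a price for each good.

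Budgets break this argument, because a rival with value $1000$ and budget $1$ would block the good while yielding almost no revenue. His value must be deflated by his marginal utility of money. That depends on the prices he faces, and hence on the report of the buyer he blocks, who can then manipulate her own price. We remove this circularity by simulating two markets that visit the buyers in opposite orders.

\subsection{Layout of the paper}

Section \ref{sec:model} sets up the model and Section \ref{sec:main} states the results. Section \ref{sec:lit} covers earlier work, and Section \ref{sec:disc} comments on the assumptions. The longer proofs are in the appendices.

\section{The model}\label{sec:model}

There are $n$ buyers and $k$ goods, with one unit of each good. An {\sl outcome} for a buyer is a pair $(x,t)\in[0,1]^k\times\mathbb{R}$, where $x_j$ is her probability of getting good $j$ and $t$ is her payment. A {\sl menu} is a set of outcomes that contains the null outcome $(0,0)$.

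\medskip
{\bf Preferences.} A {\sl budget-constrained buyer} has a type $\theta=(v,b)$, where $v\in\mathbb{R}^k_+$ and $b\in(0,\infty]$. Her utility is $v\cdot x-t$, and an outcome is {\sl affordable} if $t\le b$. Her choice set $Ch(X;\theta)$ consists of the best affordable outcomes in the menu $X$.

A {\sl firm} has a type $\theta=(v,w,b)$. Its agent has values $v$ and budget $b$. Its manager has values $w\in\mathbb{R}^k_+$ and utility $w\cdot x-t$. The agent compares her own best affordable outcome with the manager's best outcome in the whole menu, and the firm gets whichever she prefers. We let $Ch(X;\theta)$ be the set of outcomes that can arise in this way under some breaking of ties. For one good, and apart from ties, this is the rule of Mishra and Paramahamsa (2022). We use three immediate consequences.
\begin{itemize}
\item[(F1)] The agent weakly prefers a chosen outcome to every affordable outcome.
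\item[(F2)] A chosen outcome with $t>b$ is best for the manager.
\item[(F3)] If an outcome is best for the manager, and the agent weakly prefers it to every affordable outcome, then it is in $Ch(X;\theta)$.
\end{itemize}
Values are {\bf ordered} if $v\ge w$ coordinatewise at every type. Budgets are {\bf public} if all types of a given firm have the same budget.

\medskip
{\bf Prior.} The types $\theta_1,\dots,\theta_n$ are independent. Each has an arbitrary distribution with finite support, and reports range over this support.

\medskip
{\bf Mechanism.} A mechanism assigns outcomes $(x_i,t_i)$ to every profile of reports, with $\sum_i x_{ij}\le1$ for each $j$. It is a {\bf dominant-strategy mechanism} if, for all $i$ and $\theta_{-i}$, the outcome of each type $\theta_i$ lies in $Ch(X_i(\theta_{-i});\theta_i)$. Here $X_i(\theta_{-i})$ consists of the null outcome and the outcomes that $i$ can get by some report against $\theta_{-i}$.

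The {\sl interim outcome} $(Q_i(\theta_i),p_i(\theta_i))$ is the expectation of $(x_i,t_i)$ over $\theta_{-i}$. The mechanism is {\bf Bayesian} if each type's interim outcome lies in its choice set from the menu formed by all of $i$'s interim outcomes and the null outcome. Such a mechanism can be run by charging $p_i(\theta_i)$ up front, as in an all-pay auction. In both definitions the null outcome takes care of participation.

Let $\RB$ and $\RD$ be the suprema of expected revenue over Bayesian and over dominant-strategy mechanisms. In proofs we write $D$ for $\RD$, and $y^+$ for $\max(y,0)$.

\section{The cost of dominant strategies}\label{sec:main}

\begin{theorem}\label{th:main}
For budget-constrained buyers, the following hold for every $n$, every $k$ and every prior.
\begin{enumerate}
\item $\RB\le 60\,\RD$.
\item If all budgets are infinite, then $\RB\le 4\,\RD$.
\item If no buyer may receive more than $d$ goods, where $d$ is a positive integer, then $\RB\le(28+4\ln d)\,\RD$.
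\end{enumerate}
\end{theorem}

In part (3), both classes of mechanisms must satisfy $\sum_jx_{ij}\le d$. By the integrality of bipartite flows, such an allocation is a lottery over assignments that give each buyer at most $d$ goods. The case $d=1$ is unit demand.

\medskip
\noindent{\sc Proof sketch of (1).} Each good is split into thirds. Two thirds stock two {\sl shops}, whose prices rise as they sell. We simulate one shop with the buyers in the order $1,\dots,n$ and the other with the buyers in reverse order. The prices that $i$ meets in these simulations do not depend on her report. She may buy from both shops, and she may use a ticket to buy from the last third at the higher of her two shop prices.

Access to the shops puts a floor under her marginal utility of money. As a result, she uses a ticket for a good only if she raised its price in both simulations above both of the prices she met. At most one buyer can do so, which gives feasibility. Finally, we tune the shops so that their revenue covers the harm done to ticket holders. Appendix \ref{app:main} has the details, and Appendix \ref{app:unit} proves part (3). Part (2) has a short proof, which we give now.

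\begin{proof}[Proof of (2)]
Fix a Bayesian mechanism. Given the reports, select for each $i$ an interim or null outcome $(Q_i',p_i')$ and quantities $0\le x_i\le Q_i'$, with $\sum_ix_{ij}\le1$, so as to maximize
\[
\sum_i\big(v_i\cdot x_i-p_i'/2\big).
\]
Let $W$ be the maximum, and let $W_{-i}$ be the maximum when $i$ is absent. Charge $i$ the amount
\[
p_i'/2+W_{-i}-\sum_{l\ne i}\big(v_l\cdot x_l-p_l'/2\big)\ \ge\ p_i'/2 .
\]
Her utility equals the objective at her true values minus $W_{-i}$. So truthful reporting is dominant, and it gives her $W-W_{-i}\ge0$.

One feasible selection gives every buyer her own interim outcome $(Q_i,p_i)$ and rations each good in decreasing order of value. Put $Y_{ij}(y)=Q_{ij}\one\{v_{ij}>y\}$. The value lost by rationing is
\[
\Delta=\sum_j\int_0^\infty\Big(\sum_iY_{ij}(y)-1\Big)^+dy .
\]
Hence $\sum_i(v_i\cdot Q_i'-p_i'/2)\ge W\ge\sum_i(v_i\cdot Q_i-p_i/2)-\Delta$. Adding the Bayesian constraints $v_i\cdot Q_i-p_i\ge v_i\cdot Q_i'-p_i'$ gives
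\begin{equation}\label{eq:half}
\sum_ip_i'/2\ \ge\ \sum_ip_i/2-\Delta .
\end{equation}

Let $R_j=\max_y\,y\Pr[\max_iv_{ij}\ge y]$. Posting a price for each good shows that $\sum_jR_j\le D$. Since the Bayesian mechanism is feasible,
\begin{equation}\label{eq:border}
\sum_i\E Y_{ij}(y)\le\Pr[\max_iv_{ij}>y]\le\min(1,R_j/y).
\end{equation}
For numbers $Y_i\in[0,1]$ we have $\sum_iY_i-\sum_{i<l}Y_iY_l\le1-\prod_i(1-Y_i)\le1$, so $(\sum_iY_i-1)^+\le\sum_{i<l}Y_iY_l$. Independence across buyers now yields
\[
\E\Delta\le\sum_j\frac12\int_0^\infty\min(1,R_j/y)^2\,dy=\sum_jR_j\le D .
\]
By (\ref{eq:half}), $D\ge\frac12\sum_i\E p_i-D$.
\end{proof}

\subsection{Selling to managers and agents}

The constant bound extends to firms under the assumptions of Mishra and Paramahamsa (2022).

\begin{theorem}\label{th:firm}
Suppose the buyers are firms with public budgets and ordered values. Then $\RB\le134\,\RD$ for every $n$, every $k$ and every prior.
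\end{theorem}

Neither assumption can be removed.

\begin{theorem}\label{th:gap}
There are constants $C,C'>0$ such that the following hold for firms and all large $k$.
\begin{enumerate}
\item If budgets are public, then $\RB\le C\frac{\ln k}{\ln\ln k}\RD$ for every $n$ and every prior.
\item There is an instance with identically distributed firms and a public budget in which $\RB\ge C'\frac{\ln k}{\ln\ln k}\RD>0$.
\item There is an instance with identically distributed firms and ordered values in which the inequality of part (2) holds.
\end{enumerate}
\end{theorem}

In the instances for parts (2) and (3), the agent lets a deal through only if it includes a {\sl perk} that she likes. The manager would rather have a different perk. To get it he must misreport one of the many other goods he wants, and he can pick which one. Averaged over the rivals' reports, every such lie is costly. Once those reports are known, he can lie about a good so heavily demanded that he would hardly ever receive it. The proofs are in Appendices \ref{app:firm} and \ref{app:gap}.

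\section{Relation to the literature}\label{sec:lit}

The closest result is that of Yao (2015), described in the introduction. Theorem \ref{th:main} removes independence across goods, and it either lowers his factor $9$ to $4$ or allows private budgets. We borrow his idea of treating each buyer separately, with her rivals' highest values as thresholds. The device of discounting a menu to protect its revenue is usually credited to Nisan; see Balcan et al.\ (2005). The mechanism in part (2) is an affine maximizer in the sense of Roberts (1979).

\medskip
\noindent{\sc Bayesian and dominant-strategy mechanisms.} The two are equivalent for independent one-dimensional types with linear utility (Manelli and Vincent, 2010; Gershkov et al., 2013). With several goods, strict revenue gaps were found by Tang and Wang (2016) and Yao (2017), and the preprint arXiv:2612.20462 studies the gap for uniform values. Constant bounds follow from the approximate optimality of simple mechanisms when each buyer's values are independent across goods (Chawla, Malec and Sivan, 2015; Cai and Zhao, 2017; Cai, Devanur and Weinberg, 2021). Under correlation that route is closed, since simple mechanisms guarantee no positive fraction of the revenue. To our knowledge no constant bound was known in that case, with or without budgets.

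\medskip
\noindent{\sc From one buyer to many.} Alaei (2014) relaxes the supply constraints to hold in expectation and then rounds. For general correlated values his mechanism is Bayesian, while his dominant-strategy version needs a cross-monotonicity condition. Chawla et al.\ (2022, 2024) give sequential mechanisms for correlated values, but they compete with item pricings and buy-many mechanisms rather than with $\RB$. Appendix \ref{app:unit} adapts their approach of controlling each buyer's expected demand, which builds on online contention resolution (Feldman, Svensson and Zenklusen, 2016).

\medskip
\noindent{\sc Auctions with budgets.} Optimal mechanisms for one good are derived by Laffont and Robert (1996), Che and Gale (2000), Pai and Vohra (2014), and Devanur and Weinberg (2017). Carbajal and Mu'alem (2026) show that small menus can do badly even for one good when the budget is private. For many goods, Bhattacharya et al.\ (2010) give a Bayesian approximation under correlated values and a dominant-strategy approximation under independence. They point out that deterministic mechanisms cannot handle the correlated case. Scaling a buyer's values to fit her budget, as our shops do, is known as pacing (Conitzer et al., 2022).

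\section{Discussions}\label{sec:disc}

Some of the literature lets the seller demand a bond, so that nobody can overstate her budget. Theorem \ref{th:main} remains true if both classes of mechanisms have this power. Condition (B2) below then holds only against types with weakly smaller budgets. We allow each buyer to use only the tickets or outcomes of those types, and the proofs need no other change.

Lotteries cannot be avoided in our mechanisms, even for one buyer (Hart and Nisan, 2019). Independence across buyers is also needed for a constant bound (Fu et al., 2018). We assumed finite supports to avoid questions of measurability, and no bound depends on their size.

Three matters remain open. We have not found the best constants. The proof of Theorem \ref{th:main}(1) uses a fixed point, so it does not give an efficient algorithm. Finally, for firms with private budgets we show that the gap is unbounded but do not determine its order.

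\appendix

\section{Proof of Theorem \ref{th:main}(1)}\label{app:main}

We prove a slightly stronger statement, which is needed again for firms.

\begin{defn}
A {\bf benchmark} assigns an outcome $(Q_i,p_i)$ to every type of every buyer $i$ so that
\begin{itemize}
\item[(B1)] $p_i\le b_i$;
\item[(B2)] $v_i\cdot Q_i-p_i\ge v_i\cdot Q'-p'$ whenever $p'<p_i$ and $(Q',p')$ is null or is assigned to a type of $i$;
\item[(B3)] $\sum_i\E Q_{ij}\le1$ for every $j$.
\end{itemize}
\end{defn}

The interim outcomes of a Bayesian mechanism form a benchmark. So it suffices to prove the following.

\begin{prop}\label{pr:main}
Every benchmark satisfies $\sum_i\E p_i^+\le60D$.
\end{prop}

\subsection{The two shops}

Fix $c\in\mathbb{R}^k_{++}$. A shop holds one third of every good. After it has sold a quantity $y<1/3$ of good $j$, its marginal price is $c_j(1-3y)^{-2}$. A purchase that moves this price from $\pi$ to $\pi'$ therefore costs $\frac13\sqrt{c_j}(\sqrt{\pi'}-\sqrt\pi)$.

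Suppose a buyer $(v,b)$ arrives when the prices are $\pi_1,\dots,\pi_k$. Let $\alpha$ be the largest number in $(0,1]$ with
\begin{equation}\label{eq:alpha}
\frac13\sum_j\sqrt{c_j}\,\big(\sqrt{\alpha v_j}-\sqrt{\pi_j}\big)^+\le b .
\end{equation}
Her {\sl solo purchase} moves each price to $\max(\pi_j,\alpha v_j)$. It maximizes value minus $1/\alpha$ times cost, and it costs exactly $b$ if $\alpha<1$. Hence it is a best affordable purchase.

Shop $F$ makes solo sales in the order $1,\dots,n$, and shop $R$ makes them in the order $n,\dots,1$. Each shop, run alone, is a dominant-strategy mechanism. Let $\rho_j(c)$ be the sum of their expected revenues from good $j$. Then $\sum_j\rho_j(c)\le2D$.

The left side of (\ref{eq:alpha}) is continuous in $(\alpha,c,\pi)$, and it is strictly increasing in $\alpha$ wherever it is positive. Since $b>0$, it follows that $\alpha$ is continuous in $(c,\pi)$. By induction along the order of buyers, $\rho$ is continuous. Also $3\rho_j\le2\bar v$, where $\bar v$ is the largest value in any support. Fix $\delta>0$. Brouwer's theorem on $[\delta,\delta+2\bar v]^k$ gives a vector $c$ with
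\begin{equation}\label{eq:fix}
c_j=\delta+3\rho_j(c)\ \text{ for all } j,\qquad\text{and so}\qquad\sum_jc_j\le6D+k\delta .
\end{equation}
We use this $c$ from now on.

Let $\pi^F_{ij}$ and $\pi^R_{ij}$ be the prices of good $j$ when $i$ arrives at the two shops, and let $\alpha_i^F$ and $\alpha_i^R$ be her multipliers there. Put
\[
\beta_{ij}=\max(\pi^F_{ij},\pi^R_{ij}).
\]
These three prices depend only on $\theta_{-i}$.

\subsection{The mechanism}

The seller simulates both shops on the reports. He then offers buyer $i$ every {\sl plan} made of the following parts.
\begin{itemize}
\item Any purchases from the two shops, starting at the prices $\pi^F_i$ and $\pi^R_i$.
\item At most one ticket. Each benchmark outcome $(Q',p')$ of buyer $i$ with $p'>0$ is a ticket. It costs $p'/12$, and it allows her to buy up to $Q'_j/3$ of each good $j$ at the unit price $\beta_{ij}$. We treat having no ticket as the ticket $(0,0)$.
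\end{itemize}
She is given a best affordable plan for her reported type. One exists, because units priced above her value can be ignored and the remaining plans form a compact set. The set of plans does not depend on her report, so truthful reporting is dominant. It remains to choose among best plans so that supply is respected.

\begin{lemma}\label{le:plan}
Buyer $i$ has a best affordable plan that buys no more than her solo purchase in either shop, and that uses the ticket for good $j$ only if $\beta_{ij}<\min(\alpha^F_i,\alpha^R_i)\,v_{ij}$. These plans are jointly feasible.
\end{lemma}

\begin{proof}
Let $\alpha=\min(\alpha_i^F,\alpha_i^R)$ and take any best plan. Call a unit in it {\sl bad} if it is bought in a shop beyond the solo purchase, or if it is bought with the ticket at a price $\beta_{ij}\ge\alpha v_{ij}$. Every bad unit of good $j$ has price at least $\alpha v_{ij}$.

If $\alpha=1$, drop the bad units. If $\alpha<1$, the solo purchase in a shop with multiplier $\alpha$ costs exactly $b_i$. So the part of that purchase missing from the plan costs at least as much as the bad units do. Move the money spent on bad units to this part. Each unit of money bought value at most $1/\alpha$ before, and it buys value at least $1/\alpha$ now. In both cases we get a best plan with no bad units.

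With these plans, each shop sells at most $1/3$ of a good. Suppose that $i<l$ both use tickets for good $j$. Buyer $i$ precedes $l$ in shop $F$ and follows $l$ in shop $R$, so
\[
\beta_{lj}\ge\pi^F_{lj}\ge\alpha^F_iv_{ij}>\beta_{ij}
\qquad\text{and}\qquad
\beta_{ij}\ge\pi^R_{ij}\ge\alpha^R_lv_{lj}>\beta_{lj}.
\]
This is impossible. Hence tickets also account for at most $1/3$ of each good.
\end{proof}

\subsection{Bounding the revenue}

Let $S_i$ be the total payment of $i$, and put $\Delta_i=\frac13\sum_jQ_{ij}\min(v_{ij},\beta_{ij})$.

\begin{lemma}\label{le:pay}
At every profile, $S_i\ge p_i^+/12-\min(b_i,\Delta_i)/3$.
\end{lemma}

\begin{proof}
We omit the index $i$. The claim is clear if $S\ge p^+/12$. It follows from (B1) if $\Delta\ge b/4$. So suppose that $0\le S<p/12$ and $\Delta<b/4$. Her ticket $(Q',p')$ then has $p'<p$.

She could keep her shop purchases, switch to the ticket $(Q,p)$, and buy $Q_j/3$ of every good with $v_j>\beta_j$. This costs at most $S+p/12+\Delta\le b$. Since she does not gain by switching,
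\[
v\cdot Q'/3-p'/12\ \ge\ v\cdot Q/3-\Delta-p/12 .
\]
By (B2), $v\cdot(Q-Q')\ge p-p'$. The two inequalities give $(p-p')/4\le\Delta$. Hence $S\ge p'/12\ge p/12-\Delta/3$.
\end{proof}

\begin{lemma}\label{le:loss}
$\sum_i\E\min(b_i,\Delta_i)\le12D+\frac43k\delta$.
\end{lemma}

\begin{proof}
The revenue that a shop collects before $i$ arrives is at most its total revenue. So (\ref{eq:fix}) gives
\[
\E\Big[\sqrt{\pi^F_{ij}}-\sqrt{c_j}\Big]+\E\Big[\sqrt{\pi^R_{ij}}-\sqrt{c_j}\Big]\le\frac{3\rho_j}{\sqrt{c_j}}\le\sqrt{c_j}.
\]
Both bracketed terms are nonnegative. Therefore
\begin{equation}\label{eq:prices}
\E\sqrt{\beta_{ij}}\le2\sqrt{c_j}
\qquad\text{and}\qquad
\Pr[\pi^F_{ij}\le4c_j]+\Pr[\pi^R_{ij}\le4c_j]\ge1,
\end{equation}
the second by Markov's inequality. Both statements also hold conditionally on $\theta_i$.

Put $A_{ij}=\frac13\sqrt{c_j}(\sqrt{v_{ij}}-2\sqrt{c_j})^+$ and $A_i=\sum_jA_{ij}$. If $A_i>0$, a solo purchase of $i$ at prices $\pi$ costs at least
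\[
\min\Big(b_i,\sum_jA_{ij}\one\{\pi_j\le4c_j\}\Big)\ \ge\ \frac{\min(b_i,A_i)}{A_i}\sum_jA_{ij}\one\{\pi_j\le4c_j\}.
\]
By (\ref{eq:prices}), the expected cost of her two solo purchases given $\theta_i$ is at least $\min(b_i,A_i)$. Hence
\begin{equation}\label{eq:A}
\sum_i\E\min(b_i,A_i)\le2D .
\end{equation}

Next, $\min(v_{ij},\beta_{ij})\le\sqrt{v_{ij}\beta_{ij}}$ and $\sqrt{v_{ij}c_j}\le2c_j+3A_{ij}$. Using (\ref{eq:prices}) again,
\[
\E[\Delta_i\mid\theta_i]\le\frac23\sum_jQ_{ij}\sqrt{v_{ij}c_j}\le\frac43\,c\cdot Q_i+2A_i .
\]
It follows that $\E[\min(b_i,\Delta_i)\mid\theta_i]\le\frac43c\cdot Q_i+2\min(b_i,A_i)$. Take expectations and sum over $i$. By (B3), (\ref{eq:fix}) and (\ref{eq:A}), the sum is at most $\frac43(6D+k\delta)+4D$.
\end{proof}

Lemmas \ref{le:plan}--\ref{le:loss} give $D\ge\frac1{12}\sum_i\E p_i^+-4D-\frac49k\delta$. Letting $\delta\to0$ proves Proposition \ref{pr:main}.

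\section{Proof of Theorem \ref{th:main}(3)}\label{app:unit}

Deleting outcomes from a menu can raise the demand for those that remain. The next lemma controls this effect.

\begin{lemma}\label{le:thin}
Let $X$ be a finite set of outcomes with positive payments $t_o$. For each $Y\subseteq X$, let every type pick an element of $Y$ or the null outcome. Suppose there are disjoint sets of types $\Theta_o$, with probabilities $\nu_o$, such that the types in $\Theta_o$ pay at least $t_o$ whenever $o\in Y$. Then there is a random $Y\subseteq X$, independent of the type, under which each $o$ is picked with probability at most $4\nu_o$ and the expected payment is at least $\frac34\sum_o\nu_ot_o$.
\end{lemma}

\begin{proof}
Let $q_o(Y)$ be the probability that $o$ is picked from $Y$. Maximizing the expected payment over distributions of $Y$, subject to the bounds $4\nu_o$, is a linear program. It is feasible because $Y$ may be empty. By duality its value is
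\[
\min_{\lambda\ge0}\Big[\,4\sum_o\lambda_o\nu_o+\max_Y\sum_o(t_o-\lambda_o)q_o(Y)\Big].
\]
Given $\lambda$, take $Y=\{o:\lambda_o\le t_o/4\}$. The first term is at least $\sum_{o\notin Y}\nu_ot_o$. The second is at least $\frac34\sum_ot_oq_o(Y)\ge\frac34\sum_{o\in Y}\nu_ot_o$.
\end{proof}

We also need a standard tail bound. Let $Z_1,\dots,Z_n\in[0,u]$ be revealed in turn. Suppose their conditional means given the past are bounded by constants that sum to at most $\mu$. For $s\ge0$ we have $e^{sZ_i/u}\le1+(e^s-1)Z_i/u$, so Markov's inequality gives
\begin{equation}\label{eq:tail}
\Pr\Big[\sum_iZ_i>\kappa\Big]\le\exp\Big(\frac{(e^s-1)\mu-s\kappa}{u}\Big).
\end{equation}

Now fix a Bayesian mechanism. For $h=0,1,\dots$, let $u_h=2^{-h}$, and say that a number has {\sl class} $h$ if it lies in $(u_h/2,u_h]$. Put
\[
\mu_{jh}=\sum_i\E\big[Q_{ij}\one\{Q_{ij}\text{ has class }h\}\big],\qquad
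\kappa_{jh}=8\mu_{jh}+u_h\ln\frac{8d}{u_h},\qquad
\Gamma=10+2\ln(16d).
\]
Since $\sum_h\mu_{jh}\le1$ and $\sum_hu_h=\sum_hhu_h=2$, we have $\sum_h(\kappa_{jh}+u_h)\le\Gamma$.

The seller visits the buyers in order and offers scaled interim outcomes $(Q/\Gamma,p/\Gamma)$ with $p>0$. He keeps an account for every pair $(j,h)$. When such an outcome is sold, each positive $Q_j$ is added to the account of good $j$ and its class. An outcome is {\sl available} if every account $(j,h)$ that it would use currently holds at most $\kappa_{jh}$. Only available outcomes are offered. So no account exceeds $\kappa_{jh}+u_h$, and at most one unit of each good is sold. The limit of $d$ goods is clearly respected.

Each buyer picks a best affordable outcome and breaks ties toward her own scaled outcome. If that outcome is offered, she can afford it and weakly prefers it to every cheaper one, so she pays at least its price. Thus Lemma \ref{le:thin} applies to her available outcomes, with $\Theta_o$ the set of types whose scaled outcome is $o$. The seller offers the random subset given by the lemma.

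The increments of account $(j,h)$ now satisfy the hypothesis of (\ref{eq:tail}) with $u=u_h$ and $\mu=4\mu_{jh}$. Taking $s=1$, the account ever exceeds $\kappa_{jh}$ with probability at most $u_h/(8d)$. This is at most $Q_j/(4d)$ when $Q_j$ has class $h$. Since $\sum_jQ_j\le d$, every outcome is available with probability at least $3/4$. The expected revenue is therefore at least $\frac9{16\Gamma}\sum_i\E p_i^+$.

The random subsets can be drawn in advance, one for each buyer and each possible set of available outcomes. Every draw gives a dominant-strategy mechanism, and some draw earns at least the average. Finally, $16\Gamma/9\le28+4\ln d$. \qed

\section{Proofs of Theorems \ref{th:firm} and \ref{th:gap}(1)}\label{app:firm}

Fix a Bayesian mechanism for firms with public budgets. Replace each interim payment $p_i$ by $\min(p_i,b_i)$. The result is a benchmark for the agents. Indeed, an outcome that is strictly cheaper than another after this change was affordable and is unchanged, so (F1) gives (B2).

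In a dominant-strategy mechanism for the agents alone, every outcome is affordable to every type, because budgets are public. Such a mechanism is therefore also a dominant-strategy mechanism for the firms. Proposition \ref{pr:main} gives $\sum_i\E\min(p_i^+,b_i)\le60D$. Hence, for every $\Gamma\ge1$,
\begin{equation}\label{eq:split}
\sum_i\E p_i\le60\,\Gamma D+H(\Gamma),\qquad\text{where }H(\Gamma)=\sum_i\E\big[p_i\one\{p_i>\Gamma b_i\}\big].
\end{equation}

\subsection{Proof of Theorem \ref{th:firm}}

By (\ref{eq:split}), it is enough to show that $H(2)\le14D$. Suppose that every non-null outcome in a menu costs more than the budget. Since values are ordered, the manager's best outcome gives the agent nonnegative utility. By (F3), the firm may then be taken to follow its manager.

Let the price $z_j$ attain $R_j=\max_y\,y\Pr[\max_iw_{ij}\ge y]$.

\begin{lemma}\label{le:sep}
$\sum_jR_j\le3D$.
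\end{lemma}

\begin{proof}
Let $T_i$ be the set of goods $j$ for which $i$ is the first firm with $w_{ij}\ge z_j$, and let $z(T_i)$ be their total price. Then $\E\sum_iz(T_i)=\sum_jR_j$. Consider two mechanisms that visit the firms in order and charge the unit prices $z$.

In the first, firm $i$ may buy any set of remaining goods that costs more than $b_i$. If the set of all remaining goods with $w_{ij}\ge z_j$ qualifies, it is best for the manager and he takes it. So the unsold part of $T_i$ has total price at most $\min(b_i,z(T_i))$. This gives $\sum_jR_j\le D+\sum_i\E\min(b_i,z(T_i))$.

In the second, firm $i$ may buy any fractions of the remaining goods that cost at most $b_i$ in total. The agent has a best purchase that either costs $b_i$ or exhausts every good with $v_{ij}\ge z_j$, including all of $T_i$. So $\min(b_i,z(T_i))$ is at most the payment of $i$ plus the revenue from the goods in $T_i$. This gives $\sum_i\E\min(b_i,z(T_i))\le2D$.
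\end{proof}

Now put $\beta_{ij}=\max_{l\ne i}w_{lj}$, or $0$ if $n=1$. Offer firm $i$ each of its interim outcomes $(Q',p')$ with $p'>2b_i$ as a ticket. The ticket costs $p'/2$ and allows the firm to buy up to $Q'_j$ of each good $j$ at the unit price $\beta_{ij}$. The firm takes at most one ticket, and it follows its manager. He needs good $j$ only if $w_{ij}>\beta_{ij}$, so the mechanism is feasible.

Consider a type with $p_i>2b_i$ whose manager takes the ticket $(Q',p')$, possibly the null one. Put $\Delta_i=\sum_jQ_{ij}\min(w_{ij},\beta_{ij})$. His choice implies $w_i\cdot Q'-p'/2\ge w_i\cdot Q_i-\Delta_i-p_i/2$. By (F2), $w_i\cdot(Q_i-Q')\ge p_i-p'$. Hence $p'/2\ge p_i/2-\Delta_i$.

Inequality (\ref{eq:border}) holds with $w$ in place of $v$, and $\beta_{ij}$ is independent of $\theta_i$. Therefore
\begin{align*}
\sum_i\E\Delta_i&=\sum_j\int_0^\infty\sum_i\E\big[Q_{ij}\one\{w_{ij}>y\}\big]\Pr[\beta_{ij}>y]\,dy\\
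&\le\sum_j\int_0^\infty\min(1,R_j/y)^2\,dy=2\sum_jR_j .
\end{align*}
By Lemma \ref{le:sep}, $D\ge H(2)/2-6D$, as required. \qed

\subsection{Proof of Theorem \ref{th:gap}(1)}

Let $g$ be the least integer above $4e$ with $(4e/g)^g\le1/(2k)$. Put $\Gamma=g+1$, which is $O(\ln k/\ln\ln k)$. Let $X_i$ consist of the outcomes $(Q/\Gamma,p/\Gamma)$, where $(Q,p)$ is an interim outcome of $i$ with $p>\Gamma b_i$. None of them is affordable.

By (F1)--(F3), a type whose own scaled outcome lies in $Y\subseteq X_i$ may be taken to pick it from $Y$. In particular, every outcome of $Y$ is picked by some type. Let the other types pick any element of their choice sets. Draw the sets $Y_i$ from Lemma \ref{le:thin}, independently across firms.

Visit the firms in order. Offer $Y_i$ if at most $g/\Gamma$ of every good has been sold, and offer nothing otherwise. This is feasible. Apply (\ref{eq:tail}) to the unscaled sales of each good, with $u=1$, $\mu=4$, $\kappa=g$ and $e^s=g/4$. It shows that firm $i$ is offered $Y_i$ with probability at least $1/2$. This event is independent of $\theta_i$ and $Y_i$. Fixing the best draw of the sets, we get $D\ge\frac3{8\Gamma}H(\Gamma)$. By (\ref{eq:split}), $\RB\le63\,\Gamma D$. \qed

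\section{Proof of Theorem \ref{th:gap}(2) and (3)}\label{app:gap}

Let $G\ge32$ be a power of $2$. We build instances with $G^{O(G)}$ goods in which $\RB/\RD\ge G/192$. This suffices: given $k$, take the largest $G$ that fits and add worthless goods. In both instances a posted price for one good shows that $\RD>0$.

\subsection{Patterns and perks}

We write $e_j$ for the unit vector of good $j$.

\begin{lemma}\label{le:mono}
Fix a menu, a finite set $U$ and $\delta>0$. For $u\in U$, let $x^u$ be the allocation in a best outcome for a manager with values $w^u=w^0+\delta(f^u-e_{j(u)})$, where $f^u\in\mathbb{R}^k_+$. Put $Z^u=\sum_{u'\in U}x^u_{j(u')}$. Then, for every $K>0$,
\[
\sum_{u\in U}x^u_{j(u)}\le\sum_{u\in U}f^u\cdot x^u+K+\frac1K\sum_{u\in U}Z^u .
\]
\end{lemma}

\begin{proof}
This is clear if $|U|\le K$. Otherwise, add the inequalities $(w^u-w^{u'})\cdot(x^u-x^{u'})\ge0$ over all ordered pairs to get $\sum_{u,u'}(w^u-w^{u'})\cdot x^u\ge0$. Dropping the nonpositive terms $-f^{u'}\cdot x^u$ leaves
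\[
|U|\sum_ux^u_{j(u)}\le|U|\sum_uf^u\cdot x^u+\sum_uZ^u .
\]
Now divide by $|U|>K$.
\end{proof}

Put $\eta=\frac12(16G)^{-G}$, $r=4G/\eta$ and $m_0=(34G/\eta)^2$. Let $m\ge m_0$ be a multiple of $16$. A {\sl block of width $m$} has $r$ rows of $m$ goods each, and $m$ further goods called {\sl perks}. The goods in each row, and the perks, are indexed by $\mathbb{Z}_m$.

A {\sl pattern} is a vector $\sigma\in\mathbb{Z}_m^r$. Its {\sl row goods} are good $\sigma_a$ of row $a$, for each $a$. Its {\sl own perk} is the perk numbered $\sum_a\sigma_a$. Let $\chi(\sigma)$ be the indicator vector of its row goods together with all perks {\sl except} its own.

\begin{lemma}\label{le:perk}
Fix a dominant-strategy mechanism and a set $I$ of $N$ firms with $N-1\ge m/16$. Suppose these firms have independent uniform patterns in a block of width $m$, and all other randomness in the types is fixed. Suppose each of their managers has values equal to a fixed vector plus $\delta\chi(\sigma_i)$. Let $\tau_i$ be the probability that $i$ gets its own perk if it pays more than its budget, and $0$ otherwise. Then $\frac1N\sum_{i\in I}\E\tau_i\le4/G$.
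\end{lemma}

\begin{proof}
Let $I_{ia}$ indicate that at least $G$ other firms in $I$ have the same good as $i$ in row $a$. Let $\eta'=\E I_{ia}$. Considering only $m/16$ of the other firms, we get
\[
\eta'\ge\binom{m/16}{G}m^{-G}\Big(1-\frac1m\Big)^{m/16}\ge\frac{15}{16}(16G)^{-G}\ge\eta .
\]

Fix $i$, a row $a$, and everything except $\sigma_{ia}$. This fixes the menu of $i$. Let $U$ be the set of values of $\sigma_{ia}$ at which $I_{ia}=1$ and $i$ pays more than its budget. By (F2), Lemma \ref{le:mono} applies, where $f^u$ indicates good $u$ of row $a$ and $j(u)$ is the resulting own perk. These perks are distinct. Take $K=\sqrt m$, divide by $m$, and average over what was fixed:
\[
\E[\tau_iI_{ia}]\le\E[y_{ia}I_{ia}]+\frac{1+\E Z_i}{\sqrt m}.
\]
Here $y_{ia}$ is the probability that $i$ gets its good in row $a$, and $Z_i$ is its total allocation of perks.

A good in row $a$ that is shared by more than $G$ patterns is allocated at most once. So $\sum_iy_{ia}I_{ia}\le\frac1G\sum_iI_{ia}$. Also $\sum_iZ_i\le m\le16N$. Writing $C_i=\sum_aI_{ia}$, we obtain
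\[
\frac1N\sum_{i\in I}\E[\tau_iC_i]\le r\Big(\frac{\eta'}G+\frac{17}{\sqrt m}\Big).
\]
The rows are independent, so $C_i$ is binomial with parameters $r$ and $\eta'$. By Chebyshev's inequality, $\Pr[C_i<r\eta'/2]\le4/(r\eta')\le1/G$. Therefore
\[
\frac1N\sum_{i\in I}\E\tau_i\le\frac1G+\frac2G+\frac{34}{\eta\sqrt m}\le\frac4G . \qedhere
\]
\end{proof}

\subsection{Proof of part (2)}

Take one block of width $m=m_0$, which is a multiple of $16$, and $n=m/4$ firms with independent uniform patterns. The manager has values $\chi(\sigma)$. The agent values the firm's own perk at $1$ and everything else at $0$. The budget is $1/G$.

Consider the following mechanism. Each firm claims the row goods and the own perk of its reported pattern, and it pays $1/5$. A claim is uncontested with probability at least $3/4$. By granting uncontested claims with suitable probabilities, the seller delivers each row good with interim probability exactly $1/2$ and the perk with interim probability exactly $1/4$.

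A false pattern costs the manager at least $1/2$ in row goods and gains him at most $1/4$ in perks. So the truthful outcome is his best, and it gives him positive utility. It also gives the agent positive utility, and only the null outcome is affordable. By (F3) the mechanism is Bayesian, and $\RB\ge n/5$.

In a dominant-strategy mechanism, firm $i$ either pays at most $1/G$ or, by (F1), pays at most $\tau_i$. Lemma \ref{le:perk} gives $\RD\le5n/G$. The ratio is at least $G/25$, and there are $(r+1)m=G^{O(G)}$ goods. \qed

\subsection{Proof of part (3)}

With ordered values, the agent blocks the manager only when she has an attractive cheap alternative. We supply such alternatives through the outcomes meant for firms with lower values.

\medskip
\noindent{\sc The instance.} Let $q=1+\log_2G$ and $L=Gq$. Let $n$ be the least multiple of $2^{L+2}$ for which the numbers $m_\ell=4n2^{-\ell}$ and $M=4n$ satisfy
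\begin{equation}\label{eq:size}
m_L\ge\max(m_0,32LG)\qquad\text{and}\qquad\sqrt M\ge17\cdot2^LLG .
\end{equation}
For each {\sl level} $\ell=1,\dots,L$, there is a block of width $m_\ell$ and there are $M$ {\sl main goods}. Since $2^L=(2G)^G$, the total number $k_0$ of goods is $G^{O(G)}$. Put $\delta=1/k_0$ and $\Lambda=3G2^L$.

A firm has level $\ell$ with probability $2^{-\ell}$. With the remaining probability it has zero values and budget $1$. A firm of level $\ell$ makes the following independent uniform draws: a pattern $\sigma$ in block $\ell$, its own main good at level $\ell$, and one {\sl favorite} main good at each level $h\le\ell-q$.
\begin{itemize}
\item The manager values the firm's own main good at $2^\ell$. He has values $\delta\chi(\sigma)$ on block $\ell$. At each level $h\le\ell-q$, he values every main good except the favorite at $\delta$. His other values are $0$.
\item The agent has the manager's values, plus $\Lambda$ for the own perk and $\Lambda$ for each favorite. So values are ordered.
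\item The budget is $b_\ell=2^\ell/G=2^{\ell-q+1}$.
\end{itemize}

\noindent{\sc A Bayesian mechanism.} A firm that reports level $\ell$ claims its row goods, its own perk and its own main good, and it pays $2^\ell/16$. Each claim is uncontested with probability at least $3/4$. The seller grants the three kinds of claims with interim probabilities $1/2$, $1/4$ and $1/8$. The zero type gets the null outcome, which is its choice.

The truthful outcome gives the manager positive utility. As in part (2), he loses by changing the pattern. He also loses by changing the main good, and the reported favorites do not affect the outcome. An outcome of another level is worth at most $\delta/8$ to him and costs at least $1/8$. So the truthful outcome is his best.

The agent gets utility at least $\Lambda/4$ from the truthful outcome. Every affordable non-null outcome belongs to a lower level and gives her less than $\Lambda/8$. By (F3) the mechanism is Bayesian, and $\RB\ge nL/16$.

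\medskip
\noindent{\sc Dominant-strategy mechanisms.} Fix one. Suppose firm $i$ pays more than its budget. Let $\xi_i$ be its probability of getting its own main good, and let $\phi_i$ be the sum of its probabilities of getting its own perk and its favorites. If it pays at most its budget, set $\xi_i=\phi_i=0$.

By (F2), a firm of level $\ell$ that exceeds its budget pays at most $2^\ell\xi_i+1$. The zero type pays at most $0$. Write $\E_\ell$ for the expectation given that $i$ has level $\ell$, averaged over $i$. Then the revenue per firm is at most
\begin{equation}\label{eq:rev}
\frac LG+1+\sum_\ell\E_\ell\,\xi_i .
\end{equation}

\noindent{\sc Step 1: $\E_\ell\,\phi_i\le6/G$ for every $\ell$.} Condition on the levels of all firms, and let $N$ of them have level $\ell$. Suppose first that $N-1\ge m_\ell/16$. By Lemma \ref{le:perk}, own perks contribute at most $4/G$ on average over these $N$ firms.

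For the favorite at level $h$, fix everything else, and let $U$ be the set of its values at which $i$ exceeds its budget. Apply Lemma \ref{le:mono} with $f^u=0$ and $K=\sqrt M$, and divide by $M$. The $N$ firms receive at most $M$ main goods of level $h$ in total. So this favorite contributes on average at most
\[
\frac{1+M/N}{\sqrt M}\le\frac{17\cdot2^L}{\sqrt M}\le\frac1{LG}.
\]
All favorites together contribute at most $1/G$.

Given that $i$ has level $\ell$, the number $N-1$ is binomial with mean at least $m_\ell/8$. By Chebyshev's inequality, it is below $m_\ell/16$ with probability at most $32/m_\ell$. Since $\phi_i\le L$, this event contributes at most $1/G$ by (\ref{eq:size}).

\medskip
\noindent{\sc Step 2: sales at low levels block sales at high levels.} Fix $i$, $\theta_{-i}$ and $s\in(0,1)$. With probabilities taken over $\theta_i$, put
\[
F_\ell=\Pr[\xi_i>s\mid\text{level }\ell],\qquad
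J_\ell=\Pr[\phi_i+1/G>s\mid\text{level }\ell].
\]
Call a main good {\sl exposed} if it is the own main good of some type with $\xi_i>s$. The fraction of exposed main goods at level $h$ is at least $F_h$.

Suppose a type of level $\ell$ exceeds its budget and has an exposed favorite at level $h$. The menu then contains an outcome that gives this favorite with probability above $s$ and costs at most $2^h+1\le b_\ell$. By (F1),
\[
\Lambda\phi_i+2^\ell+1>\Lambda s-b_\ell ,
\]
and so $\phi_i+1/G>s$. The favorites are independent and uniform, so
\[
F_\ell\le J_\ell+\prod_{h\le\ell-q}(1-F_h)\le J_\ell+\exp\Big(-\sum_{h\le\ell-q}F_h\Big).
\]

Suppose the partial sums of $F$ first reach $\ln L$ at level $\ell_0$. The levels below $\ell_0+q$ then contribute at most $\ln L+q$, and every later level has $F_\ell\le J_\ell+1/L$. Hence
\[
\sum_\ell F_\ell\le\ln L+q+1+\sum_\ell J_\ell .
\]
This also holds if the partial sums never reach $\ln L$. Integrate over $s$, average over $\theta_{-i}$ and $i$, and use Step 1. We get
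\[
\sum_\ell\E_\ell\,\xi_i\le\ln L+q+1+\frac{7L}G .
\]

Since $L/G=q$ and $\ln L\le2q$, the bound (\ref{eq:rev}) is at most $11q+2\le12q$. Thus $\RD\le12qn$ and $\RB\ge Gqn/16$, so the ratio is at least $G/192$. \qed

\section*{References}
\begingroup
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

Alaei, S. (2014). Bayesian combinatorial auctions: Expanding single buyer mechanisms to many buyers. {\it SIAM Journal on Computing} 43.

Balcan, M.-F., A. Blum, J. Hartline and Y. Mansour (2005). Mechanism design via machine learning. {\it FOCS}.

Bhattacharya, S., G. Goel, S. Gollapudi and K. Munagala (2010). Budget constrained auctions with heterogeneous items. {\it STOC}.

Briest, P., S. Chawla, R. Kleinberg and S. M. Weinberg (2015). Pricing lotteries. {\it Journal of Economic Theory} 156.

Cai, Y., N. Devanur and S. M. Weinberg (2021). A duality-based unified approach to Bayesian mechanism design. {\it SIAM Journal on Computing} 50.

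Cai, Y. and M. Zhao (2017). Simple mechanisms for subadditive buyers via duality. {\it STOC}.

Carbajal, J. C. and A. Mu'alem (2026). Evaluating the performance of approximation mechanisms under budget constraints. arXiv:2602.14120.

Chawla, S., D. Christou, T. Dang, Z. Huang, G. Kehne and R. Rezvan (2024). A multi-dimensional online contention resolution scheme for revenue maximization. arXiv:2404.14679.

Chawla, S., D. Malec and B. Sivan (2015). The power of randomness in Bayesian optimal mechanism design. {\it Games and Economic Behavior} 91.

Chawla, S., R. Rezvan, Y. Teng and C. Tzamos (2022). Buy-many mechanisms for many unit-demand buyers. arXiv:2204.01962.

Che, Y.-K. and I. Gale (2000). The optimal mechanism for selling to a budget-constrained buyer. {\it Journal of Economic Theory} 92.

Conitzer, V., C. Kroer, E. Sodomka and N. Stier-Moses (2022). Multiplicative pacing equilibria in auction markets. {\it Operations Research} 70.

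Devanur, N. and S. M. Weinberg (2017). The optimal mechanism for selling to a budget constrained buyer: The general case. {\it EC}.

Feldman, M., O. Svensson and R. Zenklusen (2016). Online contention resolution schemes. {\it SODA}.

Fu, H., C. Liaw, P. Lu and Z. G. Tang (2018). The value of information concealment. {\it SODA}.

Gershkov, A., J. Goeree, A. Kushnir, B. Moldovanu and X. Shi (2013). On the equivalence of Bayesian and dominant strategy implementation. {\it Econometrica} 81.

Hart, S. and N. Nisan (2019). Selling multiple correlated goods: Revenue maximization and menu-size complexity. {\it Journal of Economic Theory} 183.

Laffont, J.-J. and J. Robert (1996). Optimal auction with financially constrained buyers. {\it Economics Letters} 52.

Manelli, A. and D. Vincent (2010). Bayesian and dominant-strategy implementation in the independent private-values model. {\it Econometrica} 78.

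Mishra, D. and K. Paramahamsa (2022). Selling to a manager and a budget-constrained agent. arXiv:2202.10378.

Myerson, R. (1981). Optimal auction design. {\it Mathematics of Operations Research} 6.

{\it Optimal multi-item auctions and the cost of dominant strategies} (2026). Preprint, arXiv:2612.20462.

Pai, M. and R. Vohra (2014). Optimal auctions with financially constrained buyers. {\it Journal of Economic Theory} 150.

Roberts, K. (1979). The characterization of implementable choice rules. In {\it Aggregation and Revelation of Preferences}, North-Holland.

Tang, P. and Z. Wang (2016). Optimal auctions for negatively correlated items. {\it EC}.

Yao, A. C.-C. (2015). An $n$-to-1 bidder reduction for multi-item auctions and its applications. {\it SODA}.

Yao, A. C.-C. (2017). Dominant-strategy versus Bayesian multi-item auctions: Maximum revenue determination and comparison. {\it EC}.

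\endgroup

\end{document}
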